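\documentclass[11pt]{amsart}
\usepackage{amssymb,a4wide,hyperref}
\renewcommand{\thesubsection}{\thesection(\roman{subsection})}
\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\W}{\mathbb W}
\newcommand{\bN}{\mathbf N}
\newcommand{\ft}{\mathfrak t}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
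\newcommand{\la}{\lambda}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spin}{Spin}

\begin{document}

\title[Compact Coulomb branches]{Compact Coulomb branches and irreducible symplectic varieties arising from exceptional groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Coulomb branch of a pair $(G,\bN)$ is an affine symplectic variety fibered in algebraic tori. We construct a projective counterpart when $G$ is simple, simply connected and not of type $C$, and $\bN$ satisfies the anomaly equations of a six-dimensional gauge theory. It is a $\QQ$-factorial terminal irreducible symplectic variety, with a principally polarized Lagrangian fibration over Looijenga's weighted projective space.

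The groups $G_2$, $F_4$, $E_6$, $E_7$ and $\Spin(n)$, $7\le n\le14$, give twelve distinct deformation types with simply connected smooth locus. None is that of a moduli space of sheaves on a K3 or abelian surface.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a complex reductive group of rank $r$, and $\bN$ a representation. Braverman, Finkelberg and Nakajima define the Coulomb branch of $(G,\bN)$ by a convolution algebra \cite{BFN18}, and in \cite{BFN19} they recover it from a commutative ring object on the affine Grassmannian. It has dimension $2r$, and it maps to $\ft/\W$ with general fiber the dual torus $T^\vee$. Ring objects provide a large supply of symplectic varieties. Being spectra of rings, these are all affine.

Compact symplectic varieties are much harder to find. The main sources are moduli spaces of sheaves on K3 and abelian surfaces \cite{PR24}, terminalizations of finite quotients \cite{Men22,BGMM24}, relative Prym varieties \cite{MT07,BCGPSV24}, and intermediate Jacobians \cite{LLX24}; see also \cite{Car26}. Physics suggests another source. Intriligator \cite{Int00} argues that a little string theory on a $3$-torus has a \emph{compact} hyper-K\"ahler Coulomb branch, and in several families he identifies it with a moduli space of instantons. The simplest little string theories are six-dimensional gauge theories with
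\[
 \tr_{\bN}x^4=\tr_{\mathfrak g}x^4\qquad(x\in\mathfrak g),
\]
and this equation has solutions for exceptional groups \cite{BIKMSV96,BDHMRV16}.

The purpose of this paper is to construct these compact Coulomb branches directly from $(G,\bN)$. The base becomes compact once $\ft$ is replaced by the tensor product of an elliptic curve and the coroot lattice, as for elliptic Coulomb branches (cf.\ \cite{FMP23}). To make the fibers compact we divide $T^\vee$ by a lattice depending on a formal parameter $q$. A product of theta functions over weights and roots gives a first approximation to this lattice. We prove that it has a unique correction with the behavior of the Seiberg-Witten curve along each root divisor. The corrected family turns out to be algebraic, and it compactifies to an irreducible symplectic variety $X$ (Theorem~\ref{thm:main}). No K3 surface, abelian surface or Fano variety enters the construction.

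The second purpose is to study the examples. We show that $X_{\mathrm{reg}}$ is simply connected, bound $b_2(X)$ from below, and compute the Fujiki constant up to $r$-th powers (Theorem~\ref{thm:ex}). For $F_4$, $E_6$, $E_7$ we get varieties of dimensions $8$, $12$, $14$. They are deformation equivalent neither to moduli spaces of sheaves on K3 or abelian surfaces nor to Prym fibrations of double covers over projective space. We know no other construction of them.

Let us say which ideas are borrowed. As in \cite{BFN18}, everything is reduced to semisimple rank one; the ring objects themselves are not used in the proofs. The rank one model is the curve of \cite{SW94}. To make the models along different roots compatible we use the contact term equation of \cite{LNS98}, which comes from the blowup formula of Donaldson theory (cf.\ \cite{MW98}). It was used as a recursion in \cite{EMM99}, and proved for instanton counting in type $A$ in \cite{NY05}. Here it serves as a local definition, so no instanton moduli space is needed. The last step is the compactification theorem of Sacc\`a \cite{Sac24} and Liu-Liu-Xu \cite{LLX24}. That theorem assumes that the symplectic form extends to a smooth compactification, and we show that this is automatic in our situation (Lemma~\ref{lem:extend}).

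Some natural questions are left open. We do not compute $b_2(X)$ exactly. In type $A$ we expect to recover the known manifolds of types $K3^{[n]}$ and OG10, but we only give numerical evidence. We have not compared the examples for $G_2$ and $\Spin(n)$ with all known quotients and Prym varieties, and some of them may occur there.

The paper is organized as follows. The results are stated in \S\ref{sec:state}. In \S\ref{sec:one} we study the rank one model, and in \S\ref{sec:pre} we construct the correction to the lattice. The two theorems are proved in \S\S\ref{sec:main},~\ref{sec:ex}.

\subsection*{Notation}
From now on $G$ is simple, simply connected and not of type $C$, where $A_1=C_1$ and $B_2=C_2$. Thus $r\ge2$, and every root is primitive in the weight lattice. The coroot lattice is $\Lambda$, the Weyl group is $\W$, $\ft=\CC\otimes\Lambda$ and $T^\vee=\Hom(\Lambda,\mathbb G_m)$. The invariant form $(\ ,\ )$ takes the value $2$ on short coroots. We write $\partial_\la$ for the derivative along $\la\in\ft$. An open subset is \emph{big} if its complement has codimension at least $2$. A projective symplectic variety is \emph{irreducible symplectic} if its symplectic form generates the algebra of reflexive forms on every finite quasi-\'etale cover.

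\section{Compact Coulomb branches}\label{sec:state}

\subsection{Anomaly free data}
Let $E=\CC/L$ be an elliptic curve and $\sigma$ its Weierstrass sigma function. Put $A=E\otimes\Lambda$. By \cite{Loo76},
\[
 B=A/\W\cong\PP(g_0,\dots,g_r),
\]
where $g_0=1,g_1,\dots,g_r$ are the comarks of the affine Dynkin diagram.

Write $\bN=\bigoplus\bN_i$ as a sum of nontrivial irreducible representations, and choose \emph{masses} $m_i\in\CC$ which are not torsion in $E$. Sums and products over $w$ run over the nonzero weights of $\bN$ with multiplicity, and $m_w=m_i$ for a weight of $\bN_i$. Those over $\alpha$ run over all roots. We call the data \emph{anomaly free} if
\begin{equation}\label{eq:anomaly}
 \sum_w w^4=\sum_\alpha\alpha^4,\qquad \sum_w w^3=0,\qquad \sum_w m_ww^3=0
\end{equation}
as polynomials on $\ft$. The last two conditions are automatic outside type $A$. For $\la,\mu\in\Lambda$ and $a\in\ft$ put
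\[
 b(\la,\mu)=\prod_w\sigma(w(a)+m_w)^{w(\la)w(\mu)}\prod_\alpha\sigma(\alpha(a))^{-\alpha(\la)\alpha(\mu)}.
\]
We will see in \eqref{eq:period} that this is a rational function on $A$. The divisors $\alpha(a)=0$ and $w(a)+m_w=0$ in $A$ are called \emph{root walls} and \emph{matter walls}.

\subsection{The main theorem}
Let $K=\CC((q))$ and $\cF=\CC(A)((q))$. For $F\in q\,\CC(B)[[q]]$ consider the symmetric pairing
\begin{equation}\label{eq:Pi}
 \Pi(\la,\mu)=q^{(\la,\mu)}\,b(\la,\mu)\exp(\partial_\la\partial_\mu F)\in\cF^\times .
\end{equation}
Its valuation is positive definite. Hence $T^\vee/\Pi(\Lambda)$ is a principally polarized abelian variety over $\cF$ \cite{Mum72,FC90}. We fix an isomorphism $\overline K\cong\CC$ over $\overline\QQ$, and use it to regard varieties over $\overline K$ as complex varieties.

\begin{Theorem}\label{thm:main}
For anomaly free data there are a series $F\in q\,\CC(B)[[q]]$ and a continuous $K$-automorphism $\rho$ of $\CC(B)((q))$, congruent to the identity modulo $q$, with the following properties.

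\textup{(1)} $T^\vee/\Pi(\Lambda)$ is the base change along $\rho\colon K(B)\to\cF$ of a principally polarized abelian variety $J$ over $K(B)$.

\textup{(2)} Over $\overline K$, $J$ is the generic fiber of a Lagrangian fibration $\pi\colon X\to\PP(g_0,\dots,g_r)$, where $X$ is a projective, $\QQ$-factorial, terminal, irreducible symplectic variety of dimension $2r$.
\end{Theorem}

We call $X$ a \emph{compact Coulomb branch}. The series $F$ is characterized in Theorem~\ref{thm:F}.

\subsection{Examples}
The adjoint representation satisfies \eqref{eq:anomaly} for every $G$. The following table lists other solutions, which are familiar from F-theory \cite{BIKMSV96}. Here $V$ is the vector representation, $S$ is a spin or half-spin representation, and $f$ is the dimension of the space of masses allowed by \eqref{eq:anomaly}.
\[
\begin{array}{l|l|c|l|c|c}
G&\bN&\dim X&B&\prod g_i&f+6\\ \hline
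\SL(n),\ n\ge3&(V\oplus V^*)^{8}\oplus\wedge^2V\oplus\wedge^2V^*&2n-2&\PP^{n-1}&1&23\\
\SL(6)&(V\oplus V^*)^{9}\oplus\wedge^3V&10&\PP^5&1&24\\ \hline
G_2&\mathbf 7^{10}&4&\PP(1^2,2)&2&16\\
\Spin(7)&V^3\oplus S^8&6&\PP(1^3,2)&2&17\\
\Spin(8)&(V\oplus S_+\oplus S_-)^4&8&\PP(1^4,2)&2&18\\
\Spin(9)&V^5\oplus S^4&8&\PP(1^3,2^2)&4&15\\
\Spin(10)&V^6\oplus S^4&10&\PP(1^4,2^2)&4&16\\
\Spin(11)&V^7\oplus S^2&10&\PP(1^3,2^3)&8&15\\
\Spin(12)&V^8\oplus S^2&12&\PP(1^4,2^3)&8&16\\
\Spin(13)&V^9\oplus S&12&\PP(1^3,2^4)&16&16\\
\Spin(14)&V^{10}\oplus S&14&\PP(1^4,2^4)&16&17\\
F_4&\mathbf{26}^5&8&\PP(1^2,2^2,3)&12&11\\
E_6&\mathbf{27}^6&12&\PP(1^3,2^3,3)&24&12\\
E_7&\mathbf{56}^4&14&\PP(1^2,2^3,3^2,4)&288&10
\end{array}
\]
To check the quartic identity, let $p_k$ be the trace of $x^k$ in the smallest representation. For $\SL(n)$ the traces of $x^4$ on $\mathfrak g$ and $\wedge^2V$ are $2np_4+6p_2^2$ and $(n-8)p_4+3p_2^2$. For $\SL(6)$ the trace on $\wedge^3V$ is $6p_2^2-6p_4$. For $\Spin(n)$ the trace on $\mathfrak g$ is $(n-8)p_4+3p_2^2$, and the spinors in the table contribute $3p_2^2-4p_4$. For $G_2,F_4,E_6,E_7$ the trace on $\mathfrak g$ is $10p_4,5p_4,6p_4,4p_4$.

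The Beauville-Bogomolov form $\mathsf q$ of $X$ satisfies $\int x^{2r}=(2r-1)!!\,c\,\mathsf q(x)^r$ for a positive rational number $c$ \cite{BL22}. The class $c(X)$ of $c$ modulo $r$-th powers does not depend on the normalization of $\mathsf q$, and is a deformation invariant.

\begin{Theorem}\label{thm:ex}
Let $(G,\bN)$ be in the table, and let $(E,m)$ be very general.

\textup{(1)} $c(X)=1/\prod g_i$. If $G$ is not of type $A$, then $X$ is singular.

\textup{(2)} $X_{\mathrm{reg}}$ is simply connected.

\textup{(3)} $b_2(X)\ge f+6$.
\end{Theorem}

\begin{Corollary}\label{cor:new}
The last twelve rows give pairwise distinct deformation types. None of them contains a $\QQ$-factorial terminalization of a moduli space of sheaves on a K3 surface, or of the Albanese fiber of one on an abelian surface, taken with a generic polarization. The types for $F_4,E_6,E_7$ contain no projective Lagrangian fibration over $\PP^r$ whose generic fiber has a polarization of degree a power of $2$.
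\end{Corollary}

\section{Semisimple rank one}\label{sec:one}

\subsection{Admissible potentials}
Let $\theta_2,\theta_3,\theta_4$ be Jacobi's theta constants in the nome $p=e^{\pi i\tau}$. Let $E_2=1-24p^2-\cdots$ be the Eisenstein series, and put
\[
 U=\theta_4^4-\theta_2^4=1-24p+\cdots,\qquad C=\tfrac1{16}\theta_2^4\theta_4^4=p-8p^2+\cdots.
\]
The ring of modular forms for the theta group $\langle\tau\mapsto\tau+2,\ \tau\mapsto-1/\tau\rangle$ is $\CC[U,C]$, and $C$ vanishes only at the cusp $\infty$. With $\vartheta=p\,d/dp$ we have the Ramanujan identities
\[
 \vartheta C=\tfrac13(2E_2+U)C,\qquad \vartheta U=\tfrac13(E_2-U)U-32C,\qquad \vartheta E_2=\tfrac16(E_2^2-U^2-48C).
\]

Let $R$ be a ring of formal power series over $\CC$ in finitely many variables $s_j$. Put $S=R((z))[[q]]$, and $Q=q^n$ for a fixed $n\ge1$. A prime denotes $\partial_z$, and parity refers to $z\mapsto-z$. From now on $p$ is an even element of $Qz^{-4}(R[[z]]^\times+qS)$. We extend $\vartheta$ to $S$ by $\vartheta g=g'/(\log p)'$. Define an odd element $h$, up to a fourth root of unity, and even elements $u,\delta$ by
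\[
 h^4=Q/C(p),\qquad u=U(p)h^2,\qquad\delta=u^2+64Q.
\]
Modulo $q$ we have $u\in z^2R[[z^2]]^\times$. So the even part of $S$ is $R((u))[[q]]$. We put $\partial_u=\partial_z/u'$ and
\[
 \cR=R[[u,q]]\subset S .
\]
The first nonzero coefficient in the $q$-expansion of an element of $\cR$ lies in $R[[z^2]]$.

The Ramanujan identities give
\begin{equation}\label{eq:ram}
 \vartheta u=-\frac{\delta}{2h^2},\qquad \vartheta h=-\frac{2E_2+U}{12}\,h,\qquad \vartheta^2h=\frac{\delta}{16h^3}.
\end{equation}

\begin{Lemma}\label{lem:prim}
If $\beta\in S$ is odd and $h\,\partial_u\beta\in\cR$, then $\beta=\vartheta(hg)$ for some $g\in\cR$.
\end{Lemma}

\begin{proof}
By \eqref{eq:ram} we have $h\,\partial_u\vartheta(hg)=-\frac12(\partial_u\delta\,\partial_u+\frac14)g$. Modulo $q$ the operator in parentheses multiplies $u^j$ by $(j+\frac12)^2$, so it is bijective on $\cR$. Hence we can find $g\in\cR$ such that $\beta-\vartheta(hg)$ has zero derivative. This difference is odd, so it vanishes.
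\end{proof}

\begin{Definition}
A \emph{potential} is an even element $\Phi\in R[[z]]+qS$. We attach to it
\[
 p=-Q\,(2z)^{-4}\exp(\tfrac12\Phi''),
\]
and hence $h,u,\cR$. The potential is \emph{admissible} if $k=h/u'$ belongs to $\cR$.
\end{Definition}

In that case $k$ is a unit of $\cR$, and $h^{-1}\partial_z=k^{-1}\partial_u$ preserves $\cR$. Admissibility is preserved by $q$-adic limits, and by substituting $0$ or a positive power of $q$ for a variable $s_j$.

\begin{Remark}
The function $1/h$ is a period of the Seiberg-Witten curve $y^2=Qx^3+ux^2-16x$. Admissibility says that $dz/du$ is a period of a generator of its Hodge bundle. At $q=0$ this equation defines the Coulomb branch of $(\SL(2),0)$ (cf.\ \cite{SW97,BFN18}).
\end{Remark}

\begin{Lemma}\label{lem:torsor}
\textup{(1)} Every element of $R[[z^2]]$ is the reduction modulo $q$ of an admissible potential.

\textup{(2)} Let $\Phi$ be admissible, $d\ge1$, and $e\in R((z^2))$. An admissible potential congruent to $\Phi+q^de$ modulo $q^{d+1}$ exists if and only if $e\in R[[z^2]]$.
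\end{Lemma}

\begin{proof}
We reconstruct $p$ from $k$. The equation $C/U^2=Q/u^2$ determines $p$ as a universal power series in $Q/u^2$, and $h=u^{1/2}U^{-1/2}$. Given a unit $k\in R[[u,q]]$, let $z$ be the primitive of $k\,du/h$ in $u^{1/2}R((u))[[q]]$. Modulo $q$ it is $u^{1/2}$ times a unit, so it identifies $R((u^{1/2}))[[q]]$ with $S$. By Lemma~\ref{lem:prim} we have $z=\vartheta(hg)$ with $g\in\cR$. Therefore
\[
 \Res z^2\,d\log p=\Res z\,d(hg)=-\Res gk\,du=0 .
\]
Thus $\log(-(2z)^4p/Q)$ has no $z^{-2}$ term, and equals $\frac12\Phi''$ for an admissible $\Phi$. Every admissible potential arises in this way from its own $k$, and $k$ modulo $q^d$ depends only on $\Phi$ modulo $q^d$. We are free to add an element of $R[[q]]$ to $\Phi$.

Modulo $q$ we have $p/Q=u^{-2}$, and $z$ can be any odd coordinate in $u^{1/2}$. This gives (1). Changing $k$ by an element of $q^d\cR$ changes $z$ by $q^d\zeta$ modulo $q^{d+1}$, where $\zeta$ is an arbitrary odd power series. At fixed $z$ it changes $\log p$ by $-q^d\zeta(\log p)'$. Modulo $q^{d+1}$ this is an arbitrary element of $q^dR[[z^2]]$, which gives (2).
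\end{proof}

\subsection{Derivatives in parameters}
\begin{Lemma}\label{lem:der}
Let $\Phi$ be admissible, and $D=c\,q\partial_q+\sum c_j\partial_{s_j}$ with $c,c_j\in\CC$. Then $\Phi_D=D\Phi+cnz^2$ belongs to $\cR$, and the derivation
\[
 \tilde D=D+\tfrac1{12}E_2\,\Phi_D'\,\partial_z
\]
preserves $\cR$.
\end{Lemma}

\begin{proof}
We have $D\log p=\frac12\Phi_D''$. Put $\beta=-D\log p/(\log p)'$, an odd element. The derivation $D_0=D+\beta\partial_z$ kills $p$. Hence $D_0h=\frac{cn}4h$ and $D_0u=\frac{cn}2u$, so $D_0$ preserves $\cR$. Since $\beta=D_0z$, we get
\[
 \partial_u\beta=(D_0+\tfrac{cn}2)(k/h)\in h^{-1}\cR .
\]
By Lemma~\ref{lem:prim} we can write $\beta=-\frac12\vartheta(hg)$ with $g\in\cR$. This says $\Phi_D''=(hg)'$, so $\Phi_D'=hg$ by parity. Thus $\partial_u\Phi_D=kg$, and $\Phi_D\in\cR$. Finally \eqref{eq:ram} gives
\[
 \beta=\tfrac1{12}E_2hg+h^{-1}\bigl(\tfrac1{24}ug+\tfrac14\delta\,\partial_ug\bigr),
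\]
so $D_0-\tilde D\in\cR\,h^{-1}\partial_z$.
\end{proof}

\subsection{Theta series}
Let $\Gamma$ be one of the unimodular lattices $\ZZ$ and $E_8$, with the inner product written as a dot. Put $\nu_\ZZ=\theta_3(p)$ and $\nu_{E_8}=h^{-4}$. Suppose that $v\in\Gamma$ has minimal length in $v+2\Gamma$. Then
\[
 \phi_v(\xi)=\sum_{\gamma\in\Gamma}(-1)^{\gamma\cdot v}p^{\gamma\cdot(\gamma+v)}e^{(\gamma+v/2)\cdot\xi}
\]
is a power series in $p$ and $\xi\in\Gamma\otimes\CC$.

\begin{Lemma}\label{lem:theta}
For $g\in\Gamma\otimes\cR$ we have
$(p/Q)^{v\cdot v/4}\phi_v(hg)\in\nu_\Gamma\exp(\tfrac1{24}E_2h^2\,g\cdot g)\,\cR$.
\end{Lemma}

\begin{proof}
Let $M_j$ be the part of degree $j$ in $\xi$ of
\[
 (p/C)^{v\cdot v/4}\,\phi_v(\xi)\exp(-\tfrac1{24}E_2\,\xi\cdot\xi).
\]
It is a power series in $p$. Up to a constant, $p^{v\cdot v/4}\phi_v$ is the theta function of $\Gamma$ with characteristic $[\frac v2,\frac v2]$. By Poisson summation, the substitution $(\tau,\xi)\mapsto(-1/\tau,\xi/\tau)$ multiplies it by
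\[
 (-i)^{v\cdot v}(-i\tau)^{\operatorname{rk}\Gamma/2}\exp(\xi\cdot\xi/4\pi i\tau).
\]
The factor containing $E_2$ cancels the exponential, and $C^{1/4}=\frac12\theta_2\theta_4$ is multiplied by $-i\tau$. So, for the theta group, $M_j$ has weight $4+j-v\cdot v$ if $\Gamma=E_8$, and $M_j/\theta_3$ has weight $j-v\cdot v$ if $\Gamma=\ZZ$.

These functions are holomorphic on the upper half plane and at $\infty$. They are also holomorphic at the other cusp. Indeed $C$ does not vanish there, and theta series are bounded there. For $\Gamma=\ZZ$ the denominator becomes $\theta_2$, and the numerator becomes Jacobi's $\theta_2(\xi)$ or $\theta_1(\xi)$, which is divisible by $p^{1/4}$.

Hence these functions are polynomials in $U$ and $C$. Such a polynomial of weight $d$, multiplied by $h^d$, is the same polynomial in $u$ and $Q$. Since $p/Q=h^{-4}p/C$, the assertion follows by summing over $j$.
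\end{proof}

\section{The prepotential}\label{sec:pre}

\subsection{Expansion along a root wall}\label{subsec:wall}
We introduce a parameter $t_0$ which shifts all masses, and put
\[
 c_\la(a)=\prod_w\sigma(w(a)+m_w+t_0)^{\binom{w(\la)}2}\prod_\alpha\sigma(\alpha(a))^{-\binom{\alpha(\la)}2}\qquad(\la\in\Lambda).
\]
This function has poles only over root walls. At $t_0=0$ we have $b(\la,\mu)=c_{\la+\mu}/c_\la c_\mu$.

For $\ell\in L$ and $j\in\ZZ$ recall that $\sigma(x+j\ell)=\psi(\ell)^{j^2}e^{j\eta(\ell)(x+j\ell/2)}\sigma(x)$, where $\psi(\ell)=\pm1$ and $\eta$ is additive. Extend $\eta$ to a real linear endomorphism of $\CC$, and then of $\ft=\CC\otimes\Lambda$. Define $\kappa$ by $\sum_w(m_w+t_0)\,w\otimes w=\kappa\,(\ ,\ )$. When $a$ is translated by $\ell\otimes\mu$, the polarizations of \eqref{eq:anomaly} cancel the sign, and also all cubic and quartic terms in the exponent. What remains is
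\begin{equation}\label{eq:period}
 c_\la(a+l)=c_\la(a)\exp\bigl(-\tfrac\kappa2(\la,\eta(l))\bigr)\qquad(l\in L\otimes\Lambda).
\end{equation}
In particular $b(\la,\mu)$ is periodic.

Call $y\in A$ a \emph{regular point} if its stabilizer in $\W$ is trivial. Call it a \emph{wall point} if it lies on the wall of a root $\alpha$, on no other wall, and has stabilizer $\{1,s_\alpha\}$. Regular points and wall points together form a big open subset of $A$. Since $\alpha$ is primitive, a wall point lifts to $y\in\ker\alpha\subset\ft$. Near it we write $a=y+z\alpha^\vee+s$ with $s\in\ker\alpha$. We apply \S\ref{sec:one} with $n=(\alpha^\vee,\alpha^\vee)/2$. The variables of $R$ are the coordinates of $s$, together with $t_0$ and any other parameters in use.

For each $w$ choose a double primitive of a branch of $\log\sigma$ near $w(y)+m_w$, making the same choice for $w$ and $s_\alpha w$, and evaluate it at $w(a)+m_w+t_0$. Let $\Phi_0$ be the sum of these functions, minus the similar sum over roots other than $\pm\alpha$, minus twice an even double primitive of $\log(\sigma(x)/x)$ evaluated at $x=2z$. Then $\Phi_0\in R[[z^2]]$. With $v=\alpha(\la)$ we have
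\begin{equation}\label{eq:cwall}
 c_\la=(-1)^{v(v+1)/2}(2z)^{-v^2}\exp\bigl(\tfrac12\partial_\la^2\Phi_0-\tfrac12\partial_\la\partial_{t_0}\Phi_0+\chi(\la)\bigr).
\end{equation}
Here $\chi$ is a constant $s_\alpha$-invariant linear form, which comes from the branches chosen for opposite roots.

We say that a series $F$ is \emph{admissible at $y$} if $\Phi=\Phi_0+F$ is an admissible potential. The corresponding $p$ is the square root of $\Pi(\alpha^\vee,\alpha^\vee)$ for which $p/(Qc_{\alpha^\vee})=1$ at $q=z=0$. By \eqref{eq:period}, $c_{\alpha^\vee}$ is invariant under the periods lying in $\ker\alpha$. Hence admissibility and the ring $\cR$ depend neither on the branches nor on the lift of $y$, and they are compatible with $\W$.

Let $\Gamma$ be as before. For $\la\in\Gamma\otimes\Lambda$ we have $v=\alpha(\la)\in\Gamma$, and $\partial_\la$ is a derivation with values in $\Gamma\otimes\CC$. Put $\varepsilon(v)=(-1)^{v(v+1)/2}$ for $\Gamma=\ZZ$, and $\varepsilon(v)=(-1)^{v\cdot v/2}$ for $\Gamma=E_8$.

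\begin{Proposition}\label{prop:theta}
If $\Phi$ is admissible and $\Psi\in\Gamma\otimes\cR$, then
\[
 \sum_{\la\in\Gamma\otimes\Lambda}\varepsilon(v)\,q^{(\la,\la)/2}(2z)^{-v\cdot v}
 \exp\bigl(\tfrac12\partial_\la\cdot\partial_\la\Phi+\partial_\la\cdot\Psi\bigr)
 \ \in\ \nu_\Gamma\exp\bigl(\tfrac1{24}E_2\,\Psi'\cdot\Psi'\bigr)\,\cR .
\]
\end{Proposition}

\begin{proof}
It suffices to treat each coset of $\Gamma\otimes\alpha^\vee$. Choose its representative $\la=\frac12v\otimes\alpha^\vee+\mu$, with $\alpha(\mu)=0$, so that $v$ has minimal length. Put $\Xi=\partial_\mu\Phi$ and $\xi=\Xi'+\Psi'$. By Lemma~\ref{lem:der} we have $\Xi\in\Gamma\otimes\cR$, so $\xi\in h\,\Gamma\otimes\cR$.

For both lattices $\varepsilon(v+2\gamma)(-1)^{\gamma\cdot(\gamma+v)}=\varepsilon(v)(-1)^{\gamma\cdot v}$. So the sum over the coset is a constant multiple of
\[
 q^{(\la,\la)/2}(p/Q)^{v\cdot v/4}\,\phi_v(\xi)\exp\bigl(\tfrac12\partial_\mu\cdot\Xi+\partial_\mu\cdot\Psi\bigr).
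\]
Apply Lemma~\ref{lem:theta}, and note that
\[
 \tfrac12\partial_\mu\cdot\Xi+\partial_\mu\cdot\Psi+\tfrac1{24}E_2\,\xi\cdot\xi
 =\tfrac12\tilde\partial_\mu\cdot\Xi+\tilde\partial_\mu\cdot\Psi+\tfrac1{24}E_2\,\Psi'\cdot\Psi' .
\]
The first two terms on the right lie in $\cR$ by Lemma~\ref{lem:der}.
\end{proof}

\subsection{The contact term equation}
Admissibility prescribes the polar part of $F$ along each root wall. The difficulty is to satisfy these prescriptions where several walls meet. We do so by imposing one equation that makes no reference to a particular wall.

Fix $x\in\ft$. Let $\W_x$ be its stabilizer in $\W\ltimes(L\otimes\Lambda)$, and $\W_x^0\subset\W_x$ the subgroup generated by reflections. Let $V_x$ be a ball around $x$, small enough that $V_x/\W_x$ embeds in $B$ and every lift of a root wall meeting $V_x$ contains $x$. Take a finite sum $\varphi=\sum_{j\ge1}t_j\varphi_j$, where the $t_j$ are parameters and the $\varphi_j$ are $\W_x^0$-invariant holomorphic functions on $V_x$. For a series $F=\varphi+\sum_{d\ge1}q^dF_d(a,t)$ put
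\begin{align*}
 H&=\tfrac12(a-x,a-x)+q\partial_qF,\\
 Z(\epsilon)&=\sum_{\la\in\Lambda}q^{(\la,\la)/2}c_\la
 \exp\bigl(\tfrac\kappa2(\la,\eta(x))+\tfrac12\partial_\la^2F-\tfrac12\partial_\la\partial_{t_0}F+\epsilon\,\partial_\la H\bigr),\\
 \cE(F)&=(q\partial_q)^2F+\partial_\epsilon^2\log Z(\epsilon)\big|_{\epsilon=0}.
\end{align*}

\begin{Proposition}\label{prop:local}
The equation $\cE(F)=0$ has a unique solution. Its coefficients $F_d$ are meromorphic, with poles only on root walls. The assignment $(x,\varphi)\mapsto F$ commutes with $\W\ltimes(L\otimes\Lambda)$. The solution is admissible at every wall point of $V_x$.
\end{Proposition}

\begin{proof}
Every $\la\ne0$ contributes a positive power of $q$ to $Z$. So $\cE(F)$ has no constant term, and its coefficient of $q^d$ is $d^2F_d$ plus an expression in $\varphi,F_1,\dots,F_{d-1}$. This proves the first two assertions. The third follows from \eqref{eq:period}.

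Let $y$ be a wall point. After a translation we may assume $x,y\in\ker\alpha$. The expression $\cE(F)$ makes sense for every even $F\in\varphi+qS$. We claim that $\cE(F)\in\cR$ whenever $\Phi=\Phi_0+F$ is admissible.

The series $H$ differs from $\Phi_D$, for $D=q\partial_q$, by an element of $R$. So $H\in\cR$ by Lemma~\ref{lem:der}, and similarly $\partial_{t_0}\Phi\in\cR$. Adjoin $\epsilon$ to $R$. By \eqref{eq:cwall}, $Z(\epsilon)$ is the sum in Proposition~\ref{prop:theta} for $\Gamma=\ZZ$ and
\[
 \Psi=\epsilon H-\tfrac12\partial_{t_0}\Phi+\chi(s)+\tfrac\kappa2(s,\eta(x)).
\]
The resulting factor in $\cR$ is a unit, since $Z\equiv1$ modulo $q$. Hence
\[
 \cE(F)\in DH+\tfrac1{12}E_2(H')^2+\cR=\tilde DH+\cR=\cR,
\]
as claimed.

Now start from any admissible $F\in\varphi+qS$, which exists by Lemma~\ref{lem:torsor}(1). Suppose $\cE(F)\equiv q^de$ modulo $q^{d+1}$. By the claim $e\in R[[z^2]]$. By Lemma~\ref{lem:torsor}(2) there is an admissible series congruent to $F-q^de/d^2$ modulo $q^{d+1}$, and it solves the equation to one more order. In the limit we obtain an admissible solution in $S$. By uniqueness it is the expansion at $y$ of the solution on $V_x$.
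\end{proof}

\subsection{Gluing}
From now on $t_0=0$. For a polynomial $\varphi=\sum_{j\ge1}q^j\varphi_j$, let $\cS_x(\varphi)$ be obtained from the solution above by the substitution $t_j=q^j$. It is admissible at all wall points, and
\begin{equation}\label{eq:shift}
 \cS_x(\varphi+q^dg)\equiv\cS_x(\varphi)+q^dg\pmod{q^{d+1}} .
\end{equation}
By continuity $\cS_x$ extends to power series $\varphi$.

\begin{Theorem}\label{thm:F}
There is a series $F\in q\,\CC(B)[[q]]$, with poles only on root walls, which is admissible at every wall point. It is unique up to adding an element of $q\,\CC[[q]]$.
\end{Theorem}

\begin{proof}
Cover $B$ by finitely many sets $V_x/\W_x$. Suppose that we have $\W_x$-invariant polynomials $\varphi^x$ such that the $\cS_x(\varphi^x)$ agree modulo $q^d$ on overlaps. For $d=1$ we take $\varphi^x=0$. By Lemma~\ref{lem:torsor}(2), the differences of their coefficients of $q^d$ have no poles at wall points. So they are holomorphic, and form a cocycle in $\cO_B$. Since $H^1(B,\cO_B)=0$, formula \eqref{eq:shift} lets us correct the $\varphi^x$ in degree $d$ so that they give agreement modulo $q^{d+1}$.

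In the limit the $\cS_x(\varphi^x)$ glue. The coefficients of the resulting series are meromorphic on $B$, hence rational. The first nonzero coefficient of the difference of two solutions is holomorphic on $B$, again by Lemma~\ref{lem:torsor}(2), so it is constant. This gives uniqueness.
\end{proof}

\subsection{The base}
We fix this $F$. Let $\cR_y$ be the ring $\cR$ of \S\ref{subsec:wall} at a wall point $y$, and $\hat\cO_{A,y}[[q]]$ at a regular point. We use the same letter for $y$ and its image in $B$.

\begin{Proposition}\label{prop:rho}
There is a ring automorphism $\rho=1+\sum_{d\ge1}q^d\rho_d$ of $\CC(B)[[q]]$, where the $\rho_d$ are rational differential operators, which induces an isomorphism $\hat\cO_{B,y}[[q]]\cong\cR_y$ at every regular point and wall point.
\end{Proposition}

\begin{proof}
By Chevalley's theorem $V_x/\W_x^0$ has coordinates $u_1,\dots,u_r$ spanning a $\W_x$-stable vector space. Using one more parameter $t$ in Proposition~\ref{prop:local}, put
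\[
 \hat u_i=\partial_t\,\cS_x(\varphi^x+tu_i)\big|_{t=0}.
\]
Then $\hat u_i\equiv u_i$ modulo $q$, and $u_i\mapsto\hat u_i$ is $\W_x$-equivariant. The series $\hat u_i$ has poles only on root walls. By Lemma~\ref{lem:der} it lies in $\cR_y$ at every wall point. Taylor's formula
\[
 \rho_x(g)=\sum_I\frac{(\hat u-u)^I}{I!}\,\frac{\partial^Ig}{\partial u^I}
\]
therefore defines an automorphism with the required property over $V_x/\W_x$. Indeed it maps $\hat\cO_{B,y}[[q]]$ to $\cR_y$, and is an isomorphism modulo $q$.

The automorphisms $\rho_x^{-1}\rho_{x'}$ preserve $\cO_B[[q]]$ on a big open subset of each overlap, hence on the whole overlap. They form a cocycle. The Euler sequence $0\to\cO\to\bigoplus\cO(g_i)\to T_B\to0$ gives $H^1(B,T_B)=0$ \cite{Dol82}. So we can trivialize the cocycle order by order, composing the $\rho_x$ with exponentials of vector fields. The corrected $\rho_x$ glue to $\rho$.
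\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Put $\cK=\rho(K(B))\subset\cF^\W$ and $J_\cF=T^\vee/\Pi(\Lambda)$. Via $\la\mapsto d\log e^\la$, the invariant differentials on $J_\cF$ form the space $\ft\otimes\cF$. Restricting $\partial_\la$ to $\cK$ identifies $\ft\otimes\cF$ with $T_B\otimes_\rho\cF$. We write $\iota$ for the resulting isomorphism from $T_B\otimes_\rho\cF$ to the invariant differentials.

\subsection{Descent}
\begin{Proposition}\label{prop:descent}
The principally polarized abelian variety $J_\cF$ descends to $\cK$, together with $\iota$.
\end{Proposition}

\begin{proof}
The abelian variety $E_8\otimes J_\cF$ is principally polarized. Since $E_8$ is even, its Riemann theta function is defined over $\cF$:
\[
 \Theta(\xi)=\sum_{\la\in E_8\otimes\Lambda}q^{(\la,\la)/2}\,
 \frac{\prod_w\sigma(w(a)+m_w)^{w(\la)\cdot w(\la)/2}}{\prod_\alpha\sigma(\alpha(a))^{\alpha(\la)\cdot\alpha(\la)/2}}
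 \exp\bigl(\tfrac12\partial_\la\cdot\partial_\la F+\langle\la,\xi\rangle\bigr).
\]
Take a transcendence basis $u_1,\dots,u_r$ of $\CC(B)$, and put $\Psi=\sum\epsilon_i\,\rho(u_i)$ with variables $\epsilon_i\in E_8\otimes\CC$. The $\epsilon_i$ are the coordinates on the Lie algebra given by the frame $\iota(\partial/\partial u_i)$. For $j\ge3$ let $T_j$ be the part of degree $j$ in $\epsilon$ of $\log\Theta(d\Psi)$. We claim that its coefficients lie in $\cK$.

Put $P=\Theta(0)\det(\partial_{\la_k}\rho(u_i))^4\ne0$, where $\la_k$ is a basis of $\Lambda$. Both $P$ and $T_j$ are $\W$-invariant. Then $\rho^{-1}(P)$ and $\rho^{-1}(P^jT_j)$ are the components of power series in $q$ whose coefficients are rational sections of
\[
 (\det T_B)^4\qquad\text{and}\qquad\operatorname{Sym}^j(E_8\otimes T_B)\otimes(\det T_B)^{4j}.
\]
These series do not depend on the choice of the $u_i$.

Let $y$ be a regular point or a wall point, and take local coordinates at $y$ for the $u_i$. At a regular point, $P$ and $P^jT_j$ visibly have coefficients in $\cR_y$. At a wall point the determinant lies in $h\cR_y^\times$. By Proposition~\ref{prop:theta}, $h^4\Theta(d\Psi)$ is an element of $\cR_y[[\epsilon]]$ times the exponential of a quadratic form in $\epsilon$. So the same conclusion holds.

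By Proposition~\ref{prop:rho}, each of the rational sections above is regular on a big open subset of $B$. Such sections form a finite-dimensional vector space. Hence the whole series is a section defined over $K$, and the claim follows.

Next we observe that the $T_j$ are algebraic invariants of the theta divisor and the frame. For invariant vector fields $D_1,D_2$, the function $D_1D_2\log\Theta$ is rational on $E_8\otimes J_\cF$. Up to a constant it is characterized by the property that $D_1D_2\log\Theta-D_1D_2\log g$ is regular for every local equation $g$ of the divisor. Thus any field embedding $\cF\to\CC$ takes the $T_j$ to the Taylor coefficients of the logarithm of a complex theta function with that divisor.

Consider two embeddings which agree on $\cK$. Using the frame, write the resulting complex tori as $\CC^r/M_1$ and $\CC^r/M_2$. Their theta functions differ by the exponential of a polynomial of degree at most $2$, so they define the same divisor in $E_8\otimes\CC^r$. The polarizations are principal, so the group of translations preserving this divisor is $E_8\otimes M_i$ for both $i$. Hence $M_1=M_2$, and the polarizations agree.

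In characteristic zero, principally polarized abelian varieties with a frame of differentials have no automorphisms, and are parametrized by a fine moduli scheme over $\QQ$. We have shown that two embeddings which agree on $\cK$ agree on the residue field of our $\cF$-point of this scheme. So that field is contained in $\cK$.
\end{proof}

This proves Theorem~\ref{thm:main}(1). We regard the descended $J$ as defined over $K(B)$.

\subsection{Reduction in codimension one}
\begin{Proposition}\label{prop:red}
At every prime divisor of $B_K$, the variety $J$ has semistable reduction, and $\iota$ identifies $T_B$ with the invariant differentials of the N\'eron model. The reduced divisor $\cD$ of bad reduction specializes at $q=0$ to $2\cD_{\mathrm{root}}+\cD_{\mathrm{mat}}$, where $\cD_{\mathrm{root}}$ and $\cD_{\mathrm{mat}}$ are the reduced images in $B$ of the root walls and the matter walls.
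\end{Proposition}

\begin{proof}
Let $\cV=H^1_{dR}(J)$. The uniformization gives $\cV\otimes\cF=(\ft\oplus\ft^*)\otimes\cF$, where the first summand is the Hodge subspace, and the Gauss-Manin connection is
\begin{equation}\label{eq:GM}
 \nabla(Y,\beta)=\bigl(dY,\ d\beta+(d\log\Pi)(Y,\cdot)\bigr).
\end{equation}
See \cite[III.9]{FC90}. Modulo $q$, the bilinear form $\partial_\nu\log\Pi$ with $\nu=a$ tends to the nondegenerate form $-\sum\alpha\otimes\alpha$ as $a\to0$. Hence the Hodge subspace and its first derivatives span $\cV$.

Let $y$ be a regular point or a wall point. We work in the field $\Frac(\hat\cO_{A,y})((q))$, which contains both $\cF$ and $\cR_y$. By Proposition~\ref{prop:rho}, $T_y=T_B\otimes\cR_y$ is the module of continuous derivations of $\cR_y$ over $\CC[[q]]$. We construct a free $\cR_y$-module $\cV_y$ of rank $2r$ with $T_y$ as a direct summand.

At a regular point take $\cV_y=(\ft\oplus\ft^*)\otimes\cR_y$. By \eqref{eq:Pi}, the only poles of $\nabla$ on it are logarithmic poles along matter walls, with nonzero nilpotent residues.

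At a wall point write $\partial_j=\partial_{s_j}$ and $\Phi_j=\partial_j\Phi$. The sections $(0,ds_j)$ and $(\partial_j,-d\Phi_j)$ are horizontal. So is $e^*=(0,dz)$, while $e=(\partial_z,-\sum\Phi_j'\,ds_j)$ satisfies $\nabla e=2\,d\log p\otimes e^*$. Put
\[
 e_1=h^{-1}e,\qquad e_2=he^*+\tfrac1{12}E_2h\,e,
\]
and let $\cV_y$ have basis $e_1$, $e_2$, $(0,ds_j)$, $(\partial_j,-d\Phi_j)$. The Ramanujan identities give
\[
 \nabla e_1=-\frac{2\,du}\delta\Bigl(\frac u{12}e_1+2e_2\Bigr),\qquad
 \nabla e_2=\frac{2\,du}\delta\Bigl(\frac{u^2+48Q}{72}e_1+\frac u{12}e_2\Bigr).
\]
The matrix multiplying $2\,du/\delta$ has trace $0$ and determinant $\delta/48$. So, after inverting $q$, the only pole is a logarithmic one along $\delta=0$, with nonzero nilpotent residue. The module $T_y$ has basis $h^{-1}\partial_z,\tilde\partial_j$, and
\begin{align*}
 (h^{-1}\partial_z,0)&=e_1+\textstyle\sum_j h^{-1}\Phi_j'\,(0,ds_j),\\
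 (\tilde\partial_j,0)&=(\partial_j,-d\Phi_j)+h^{-1}\Phi_j'\,e_2+\textstyle\sum_k\tilde\partial_j\Phi_k\,(0,ds_k).
\end{align*}
The coefficients lie in $\cR_y$ by Lemma~\ref{lem:der}. So $T_y$ is a direct summand of $\cV_y$.

In both cases $\cV_y\otimes\Frac\cR_y=\cV\otimes\Frac\cR_y$, because each side is spanned by $T_y$ and its first derivatives.

The closure of a prime divisor of $B_K$ in $B\times\operatorname{Spec}\CC[[q]]$ meets the special fiber in a divisor, which contains a point $y$ as above. The ring $\cR_y$ is the completed local ring of this scheme at $y$. So some height one prime of $\cR_y[1/q]$ lies over the given divisor, with ramification index one. Conversely every height one prime of $\cR_y[1/q]$ lies over a point of codimension at most one.

A logarithmic lattice with exponents in $[0,1)$ is unique. Hence at these primes $\cV_y$ is the base change of Deligne's canonical extension of $\cV$. The local monodromy of $J$ is therefore unipotent, and it is nontrivial exactly along the poles found above. Unipotent monodromy implies semistable reduction, and then the Hodge subbundle of the canonical extension consists of the N\'eron differentials \cite[Ch.~VI]{FC90}. This subbundle is $T_B$, since $T_y$ is a direct summand of $\cV_y$. Finally $\delta\equiv u^2$ modulo $q$, and $u$ reduces to a local equation of $\cD_{\mathrm{root}}$.
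\end{proof}

\begin{Remark}
For the first two rows of the table, Proposition~\ref{prop:red} gives $\deg\cD=6n+12$ and $\deg\cD=48$. These are the degrees of the discriminant of a Beauville-Mukai system of genus $n-1$ and of the dual variety of a cubic fourfold. This is our evidence that these two rows give the types $K3^{[n-1]}$ and OG10.
\end{Remark}

\subsection{The symplectic form}
We now work over $\overline K\cong\CC$. By Proposition~\ref{prop:red}, $J$ extends to a semi-abelian scheme $\cJ$ over a big smooth open subset $B^\circ\subset B$, and $\iota$ gives $\Lie\cJ\cong T^*B^\circ$. We may assume that $\cD\cap B^\circ$ is smooth. The total space $\cJ$ is smooth and quasi-projective.

View $\iota$ as a $1$-form with values in $\cV$. It is closed by \eqref{eq:GM}, since $\partial_\nu\log\Pi(\la,\mu)$ is symmetric in $\la,\mu,\nu$. This is the cubic condition of \cite{DM96}. It says that the period lattice in $T^*B^\circ$ consists of closed $1$-forms. So the canonical symplectic form descends through the exponential map to a holomorphic symplectic form $\omega$ on $\cJ$. The fibers are Lagrangian, and $[k]^*\omega=k\omega$ for $k\in\ZZ$.

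\begin{Lemma}\label{lem:extend}
The form $\omega$ extends holomorphically to any smooth projective compactification $Y$ of $\cJ$. In particular it is algebraic.
\end{Lemma}

\begin{proof}
On $B^\circ\setminus\cD$, the pullback of the Hodge metric by $\iota$ is a positive $(1,1)$-form $\varpi$. It is closed, because $\iota$ is closed and the polarization is flat. Near a smooth point of a divisor of semistable reduction, the Gram matrix of the Hodge metric in a suitable frame of N\'eron differentials is the imaginary part of a period matrix. So it is bounded below and grows at most logarithmically.

By the Skoda-El Mir theorem $\varpi$ extends to a closed positive current on $B^\circ$. Its pullback under the finite map $\PP^r\to B$ is defined on a big open subset, and extends to a closed positive current on $\PP^r$ \cite{Har74}.

Choose a smooth projective $Y'$, generically finite over $Y$, which lifts to a morphism $Y'\to\PP^r$ over $B$, and over whose function field $J[3]$ is constant. The current on $\PP^r$ has plurisubharmonic local potentials, and these pull back to $Y'$. Hence the pullback of $\varpi$ to $Y'$ has locally finite mass.

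Over a big open subset of $Y'$, the pullback of $J$ extends to a semi-abelian scheme $\cJ'$. The pullback of $\iota$ is a rational section of $\Omega^1_{Y'}\otimes(\Lie\cJ')^*$ whose Hodge norm is locally square integrable. As the Hodge metric is bounded below, this section is regular. It defines a $1$-form on the total space of $\Lie\cJ'$. The differential of that form descends to a holomorphic $2$-form $\omega'$ on $\cJ'$, which extends the pullback of $\omega$.

The map $Y'\to Y$ defines a tautological rational section $\varsigma$ of $\cJ'$. Component groups of N\'eron models are finite, so some multiple $k\varsigma$ with $k>0$ is regular on a big open subset. Then $k^{-1}(k\varsigma)^*\omega'$ extends the pullback of $\omega$ to a big open subset of $Y'$, and hence to $Y'$. Taking the trace, we see that $\omega$ extends to $Y$.
\end{proof}

\subsection{Completion of the proof}
We use the following result, which builds on \cite{Sac24}.

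\begin{Theorem}[{\cite[Theorem~1.1]{LLX24}}]\label{thm:LLX}
Let $X_0$ be a smooth quasi-projective variety with a symplectic form which extends holomorphically to a smooth compactification. Let $\pi_0\colon X_0\to B$ be a morphism to a normal projective variety whose image is big. Suppose that $\pi_0$ is not isotrivial, and that its very general fibers are simple Lagrangian abelian varieties. Then $X_0$ is an open subset of a $\QQ$-factorial terminal irreducible symplectic variety $X$, and $\pi_0$ extends to a Lagrangian fibration $X\to B$.
\end{Theorem}

Take $X_0=\cJ$. It is not isotrivial, since it has semistable bad fibers. It remains to show that $J$ is geometrically simple.

If it is not, then over a finite extension of $\cF$ it has a Rosati-symmetric endomorphism $e$, neither zero nor an isogeny, with $e^2=ke$ for some $k>0$. This lifts to the uniformization and gives an endomorphism $e$ of $\Lambda$ with $\Pi(e\la,\mu)=\Pi(\la,e\mu)$. So $\Pi(\la,\mu)=1$ for $\la\in\operatorname{im}e$ and $\mu\in\ker e$. Then $(\la,\mu)=0$ and $b(\la,\mu)=1$. The order of $b(\la,\mu)$ along the wall of $\alpha$ is $-2\alpha(\la)\alpha(\mu)$. Hence every root vanishes on one of two nonzero, orthogonal, complementary subspaces of $\ft$. This contradicts the irreducibility of the root system. Theorem~\ref{thm:main} is proved.

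\section{Proof of Theorem~\ref{thm:ex}}\label{sec:ex}

For each pair in the table, the nonzero weights of each $\bN_i$ form the orbit of a fundamental weight and have multiplicity one. The weights of $\bN$ generate the weight lattice. For very general masses the matter walls are therefore irreducible and pairwise distinct.

\subsection{The Fujiki constant}
Let $\pi\colon X\to B$ be any projective Lagrangian fibration of an irreducible symplectic variety. Let $H$ be an ample rational class on $B$, and $\theta$ a class on $X$ which is ample on a general fiber $X_b$. Since $\mathsf q(\pi^*H)=0$, the Fujiki relation gives $\int(\pi^*H)^r\theta^r=r!\,c\,\mathsf q(\pi^*H,\theta)^r$. Thus
\begin{equation}\label{eq:fujiki}
 c(X)=\frac1{r!}\int_BH^r\int_{X_b}\theta^r\qquad\text{modulo $r$-th powers.}
\end{equation}
In our case take $H=\cO(1)$, and let $\theta$ restrict to twice the principal polarization. This gives $c(X)=1/\prod g_i$.

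Outside type $A$ the base is singular, and then so is $X$ by an argument of Koll\'ar recorded in \cite{LLX24}. Suppose that $X$ is smooth, and let $V\to V/\Gamma_0\subset B$ be a quasi-\'etale orbifold chart at a singular point. Lagrangian fibrations are equidimensional \cite{Sch20}, so the normalization of $X\times_BV$ is \'etale over $X$ by purity. Thus $\Gamma_0$ acts freely on it, and the class of a general fiber in $X$ is divisible by $|\Gamma_0|$. But the closure of the zero section has intersection number one with this class. This proves (1).

\subsection{The fundamental group}
Since $g_0=1$, the base $B^\circ$ contains a big open subset of $\CC^r$, so it is simply connected. The map $\cJ\to B^\circ$ is smooth and surjective with connected fibers. By \cite[Lemma~1.5]{Nor83}, $\pi_1(\cJ)$ is a quotient of the monodromy coinvariants of $H_1$ of a general fiber. If it is nontrivial, the principal polarization gives a point of prime order $\ell$ in $J(\overline K(B))$. As $\pi_1(\cJ)$ surjects onto $\pi_1(X_{\mathrm{reg}})$, it suffices to exclude such a point.

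The point is represented by a homomorphism $t\colon\Lambda\to\CC(A)((q^{1/N}))^\times$ for some $N$, with $t^\ell=\Pi(\la,\cdot)$ for some $\la\in\Lambda$. So $b(\la,\mu)$ is an $\ell$-th power for every $\mu$. Its order along the wall of $w$ is $w(\la)w(\mu)$. Hence $\ell$ divides every $w(\la)$, and $\la\in\ell\Lambda$. We may therefore assume that $t$ takes values in $\ell$-th roots of unity.

The action of $\W$ on the uniformization agrees with the action coming from descent, since both respect $\iota$. So $t$ is $\W$-invariant, that is, $t(\alpha^\vee)^{\alpha(\mu)}=1$ for all $\alpha$ and $\mu$. Roots are primitive, so $t=1$. This proves (2).

\subsection{The second Betti number}
We count moduli of the discriminant. Spread out $X$, $\pi$, $\cD$ and an ample class over an irreducible variety defined over $\overline\QQ$. Let $\Sigma$ be the closure of the set of $\Aut(B)$-translates of the discriminants in this family, inside the projective space of divisors of that degree on $B=\PP(g_0,\dots,g_r)$. It is irreducible and defined over $\overline\QQ$, and its general member is reduced.

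By the local Torelli theorem \cite{BL22}, the deformations of $X$ preserving $\pi^*H$ and the ample class form a space of dimension $b_2(X)-4$. The pair $(X,\pi^*H)$ determines $\cD$ up to $\Aut(B)$. Hence
\[
 \dim\Sigma\le b_2(X)-4+\dim\Aut(B).
\]

On the other hand $\cD$ is a $K$-point of $\Sigma$. So $\Sigma$ contains its specialization $\cD_0=2\cD_{\mathrm{root}}+\cD_{\mathrm{mat}}$. The pairs $(E,m)$, with masses taken in $E$, form an irreducible family of dimension $f+1$, and ours is generic over $\overline\QQ$. Therefore $\Sigma$ contains the $\Aut(B)$-translates of the divisors $\cD_0$ for all general $(E,m)$.

The divisor $\cD_{\mathrm{root}}$ is the branch divisor of $A\to B$, and there are only finitely many covers of $B$ of given degree and branch divisor. So the pair $(B,\cD_0)$ determines $A$ with its walls up to finitely many choices, and $(E,m)$ up to countably many. Its automorphism group is finite, because a subgroup of finite index lifts to automorphisms of $A$ preserving an ample divisor. So these translates fill a subset of $\Sigma$ of dimension $f+1+\dim\Aut(B)$. They are nonreduced, hence lie in a proper closed subset. We obtain
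\[
 \dim\Sigma\ge f+2+\dim\Aut(B),
\]
and (3) follows.

\subsection{Proof of Corollary~\ref{cor:new}}
The twelve rows are distinguished by $\dim X$ and $c(X)$. Moduli spaces of sheaves on K3 surfaces have $c=1$, and the Albanese fibers for abelian surfaces have $b_2\le8$, also after $\QQ$-factorial terminalization \cite{PR24}. Both possibilities are excluded by Theorem~\ref{thm:ex}. Finally, by \eqref{eq:fujiki}, a fibration over $\PP^r$ with a polarization of degree a power of $2$ has $c(X)$ represented by a power of $2$. For $F_4,E_6,E_7$ the $3$-adic valuation of $\prod g_i$ is $1,1,2$, which is not divisible by $r$. \qed

\end{document}
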